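\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\St}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\Ph}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Arm}{Arm}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Regularity of the Critical Surface]
{$C^{1,\alpha}$-Regularity of the Critical Surface for Periodic Planar Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study site, bond and mixed Bernoulli percolation on a doubly periodic planar graph, with one parameter for each orbit of sites and bonds. We prove that the critical surface is a $C^{1,\alpha}$ hypersurface, and that its normal is the limiting direction of the vector of four-arm probabilities. No symmetry beyond periodicity is assumed. As corollaries, the critical curve of site--bond percolation is $C^{1,\alpha}$, and a mean-zero periodic modulation of size $\eps$ moves the threshold of the square lattice by $O(|\eps|^{1+\alpha})$.
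\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of the phase boundary in planar percolation with several parameters. Consider a tiling of $\R^2$ by closed simple polygons, called \emph{cells}. We assume that it is invariant under $\Z^2$, that there are finitely many orbits of cells, and that no point lies in more than three cells. Select $k\ge2$ orbits, with representatives $\sigma_1,\dots,\sigma_k$, and call their cells \emph{free}. Each remaining orbit has a fixed color, black or white. For $p\in(0,1)^k$, the measure $\PP=\PP_p$ colors the free cells independently, a translate of $\sigma_i$ being black with probability $p_i$ and white otherwise. We impose the non-degeneracy condition
\begin{equation}\label{ND}
\text{if all free cells have one color, then the clusters of the other color are bounded.}
\end{equation}
The \emph{critical surface} $\Sigma$ is the boundary, in $(0,1)^k$, of the set of $p$ for which an unbounded black cluster exists with positive probability.

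This setting contains percolation on every connected doubly periodic planar graph. Thicken the vertices to discs and the edges to ribbons, and fix what is left of the faces to be white. Mixed percolation has free discs and free ribbons. Site percolation has black ribbons, and bond percolation has black discs. Condition \eqref{ND} holds in all three cases.

\smallskip

By monotonicity, $\Sigma$ is a Lipschitz graph in the direction $\one=(1,\dots,1)$. Monotonicity does not exclude corners: two disjoint lattices, with one parameter each, produce one. To our knowledge, it has been open whether $\Sigma$ can have corners, apart from models in which $\Sigma$ is known explicitly. This was so even for site--bond percolation on $\Z^2$, where the best result was the Lipschitz estimate of Chayes and Schonmann \cite{CS}.

\smallskip

To state the main result, let $\Lambda_r:=[-r,r]^2$, and let $|\cdot|$ be the $\ell^1$ norm on $\R^k$. For an integer $r$, let $a_i(r,p)$ be the probability that four paths, alternately black and white, join $\partial\sigma_i$ to $\partial\Lambda_r$ in $\Lambda_r\setminus\sigma_i$. Set
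\[
a(r,p):=(a_1(r,p),\dots,a_k(r,p))\quad\text{and}\quad N^r(p):=a(r,p)/|a(r,p)|.
\]

\begin{theorem}{\rm[$C^{1,\alpha}$ critical surface]}\label{T1}
Assume \eqref{ND}. There is $\alpha>0$, depending only on the tiling, such that $\Sigma$ is locally the graph of a $C^{1,\alpha}$ function over $\one^\perp$.

Moreover, for $p\in\Sigma$ the limit $N(p):=\lim_{r\to\infty}N^r(p)$ exists and is normal to $\Sigma$ at $p$. For every compact $\K\subset(0,1)^k$ there is $C$ such that, for $p,q\in\Sigma\cap\K$ and $r\geq C$,
\[
|N^r(p)-N(p)|\le Cr^{-\alpha}\quad\text{and}\quad|N(p)-N(q)|\le C|p-q|^\alpha .
\]
\end{theorem}

The theorem requires no rotation or reflection symmetry, no self-duality, and no knowledge of the scaling limit. The exponent given by the proof is small, and we make no claim about higher regularity or about non-planar graphs.

\subsection{Mixed percolation and periodic modulations}
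We record two consequences. In site--bond percolation, all sites share one parameter and all bonds share another. In the second statement, monotonicity alone gives only the bound $C|\eps|$.

\begin{theorem}{\rm[Two-parameter models]}\label{T2}
{\rm(1)} On every connected doubly periodic planar graph, the critical curve of site--bond percolation is $C^{1,\alpha}$ in $(0,1)^2$ for some $\alpha>0$.

{\rm(2)} Consider site (resp.\ bond) percolation on $\Z^2$. Let $b$ be a doubly periodic function of mean zero on the sites (resp.\ bonds), and open $e$ with probability $t+\eps b(e)$. Then the threshold $t_c(\eps)$ is a $C^{1,\alpha}$ function near $\eps=0$, and
\[
|t_c(\eps)-t_c(0)|\le C|\eps|^{1+\alpha},
\]
where $\alpha,C>0$ depend on $b$.
\end{theorem}

\subsection{Literature review}
Critical surfaces appear in the work of Sykes and Essam \cite{SE}, and their rigorous theory on periodic graphs was developed by Kesten \cite{Kbook}. Self-duality and the star--triangle transformation identify them in special families; see \cite{Kbook,Grim,BR,GM}. For other lattices there are polynomial approximations \cite{SZ}.

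The general regularity results come from differential inequalities, which compare different kinds of pivotal probabilities up to a constant factor. This method is due to Aizenman and Grimmett \cite{AG}. It gives strict monotonicity and Lipschitz bounds, as in \cite{CS} for mixed percolation. Results of the same type hold on slabs \cite{CLS} and for a dependent model \cite{HM}.

\smallskip

The crossing estimates of Russo, Seymour and Welsh \cite{Russo,SW} have been extended under various symmetry assumptions: an axis of reflection in \cite{Kbook}, self-duality in \cite{BR}, and the symmetries of $\Z^2$ with only positive association in \cite{KST}. Boxes whose shape depends on the scale were used in \cite{BR} and, for oriented percolation, in \cite{DTT}. The device of selecting scales at which a monotone width grows moderately is taken from \cite{Tassion}.

Arm separation goes back to Kesten \cite{K87}; see also \cite{Nolin}. Garban, Pete and Schramm \cite{GPS} coupled four-arm measures across annuli with exactly four interfaces and deduced ratio limit theorems. Du, Gao, Li and Zhuang \cite{DGLZ} obtained sharp asymptotics on the triangular lattice. Gassmann, Manolescu and Mohanarangan \cite{GMM} recently proved a strong form of separation on general tilings. Beffara \cite{Beffara} had proposed comparing the pivotal probabilities of nearby sites in a mixed model as an approach to universality. Sections \ref{S4} and \ref{S5} adapt the ideas of \cite{K87,GPS}, and use the flower domains of \cite{DM}. We give full proofs, since the usual box-crossing hypothesis is not available to us.

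\subsection{New ingredients in proving $C^{1,\alpha}$-regularity}
The scheme is a discrete counterpart of Caffarelli's proof that Lipschitz free boundaries are $C^{1,\alpha}$ \cite{Caf}. A connection probability is increasing in a cone of directions in the parameter space. We show that, near $\Sigma$, each spatial scale removes a fixed fraction of the uncertainty in the direction of its gradient. The cone therefore opens to a half-space at a polynomial rate.

The first obstacle is that crossing estimates are needed without symmetry. Interfaces of a strip which start far enough apart use disjoint cells, so they behave like independent copies. Independent copies can avoid each other with high probability only if they follow a deterministic curve, and translation invariance forces this curve to be straight (Lemma \ref{L.straight}). This gives crossing estimates in suitable parallelograms at a positive fraction of scales.

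The second obstacle is that these estimates are not known at all scales, and that local surgery is delicate on a general tiling. We avoid both quasi-multiplicativity and surgery. Instead we use only that the events under study have polynomial probability. Hence their probability drops by a bounded factor at most scales, and at such scales a gain is available (Proposition \ref{P.ratio}).

\subsection{Outline}
Section \ref{S2} collects notation and standard tools. Section \ref{S3} proves the crossing estimates, and Section \ref{S4} the estimates at a single scale. In Section \ref{S5} we iterate them and prove Theorem \ref{T1}. Theorem \ref{T2} is deduced in Section \ref{S6}.

\section{Preliminaries}\label{S2}

Distances in the plane are measured in the sup norm. Let the integer $D\geq1$ bound the diameters of the cells, and choose $\sigma_i\subset\Lambda_{2D}$. (Any other fixed choice is covered by enlarging $D$ in Proposition \ref{P.frames} and discarding a few frames there.) We fix a closed cube $\K\subset(0,1)^k$ and take $p\in\K$. Constants $c,C$ depend only on the tiling unless indicated. The meaning of ``large'' may also depend on $\K$.

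After a small generic translation of the tiling, no vertex of a cell lies on a line through two rational points, and no side of a cell contains a rational point. Cutting along such lines then produces no degenerate contacts. The outer square in the definition of $a_i$ is not required to have this property.

A \emph{black path} is a path in the interior of the union of the black cells, and similarly for white. The common boundary of the two colors is a disjoint union of simple curves, the \emph{interfaces}. Each interface is lined by a black path on one side and a white path on the other. An \emph{arc} of a strip or annulus is a component of its intersection with the interfaces. The arc is \emph{crossing} if it joins the two boundary components. There is a crossing arc between any black crossing and any white crossing. A parallelogram with rational vertices has a black crossing in one direction if and only if it has no white crossing in the other.

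For polygons $S\subset\operatorname{int}S'$, let $\Arm(S,S')$ be the event that four paths of alternating colors cross $S'\setminus S$. Equivalently, at least two black clusters of $S'\setminus S$ join $\partial S$ to $\partial S'$.

We often \emph{reveal} a random set of cells, such that the event that it equals a given set depends only on the colors in that set. Conditionally on the revealed colors, the other cells keep their law. We may then read their colors from an independent copy of the configuration.

\subsection{Some standard inequalities}
We use the Harris and BK inequalities and Russo's formula \cite[Chapter 2]{Grim}. Let $E$ be an increasing event depending on finitely many cells, and let $I_\sigma$ be the probability that the free cell $\sigma$ is pivotal for $E$. The Poincar\'e inequality for product measures gives
\begin{equation}\label{poincare}
\sum_\sigma I_\sigma\ge\PP(E)(1-\PP(E)).
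\end{equation}
Talagrand's inequality (\cite{Tal}; see \cite{CEL} for unequal parameters) gives
\begin{equation}\label{talagrand}
\sum_\sigma I_\sigma\ge c(\K)\,\PP(E)(1-\PP(E))\log\frac1{\max_\sigma I_\sigma}.
\end{equation}
We also use the one-sided maximal inequality: for a finite sequence $d_j\ge0$ and $A>0$,
\begin{equation}\label{maximal}
\#\{j:\ d_j+\dots+d_{j+i-1}>Ai\text{ for some }i\ge1\}\le A^{-1}\textstyle\sum_jd_j .
\end{equation}

By \eqref{ND} and periodicity, coloring black all free cells within a bounded distance of a set prevents long white paths from meeting it. The same holds with the colors exchanged. We call this \emph{finite energy}. It implies that the clusters of a horizontal strip are almost surely bounded.

For an integer $r\ge10D$, let $e_b(r)$ be the larger of the probabilities that black crosses $[0,3r]\times[0,r]$ vertically and that black crosses $[0,r]\times[0,3r]$ horizontally. Define $e_w(r)$ likewise for white.

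\begin{lemma}{\rm[Finite-size criterion]}\label{L.finite}
There are absolute constants $\delta_0\in(0,\frac12)$ and $c,C>0$ with the following property. If $e_b(r)<\delta_0$, then a black path joins $\Lambda_r$ to $\partial\Lambda_n$ with probability at most $Ce^{-cn/r}$, and white percolates. The same holds with the colors exchanged.
\end{lemma}

\begin{proof}
This is the usual block argument; compare \cite[Chapter 5]{Kbook}. Tile the plane by squares of side $r$. Call a square bad if a black path joins it to the boundary of the concentric square of side $3r$. These events have probability at most $4\delta_0$ and a bounded range of dependence, so the Peierls bound applies.
\end{proof}

Let $\Ph_-$ (resp.\ $\Ph_+$) be the set of $p\in(0,1)^k$ such that $e_b(r)<\delta_0$ (resp.\ $e_w(r)<\delta_0$) for some $r\geq 10D$. These sets are open and disjoint, $\Ph_+$ is increasing, and $\Ph_-$ is decreasing. We say that $p$ is \emph{$R$-critical} if $e_b(r),e_w(r)\ge\delta_0$ for all integers $r\in[10D,R]$.

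\subsection{Frames}

\begin{definition}
Let $P$ be a parallelogram with rational vertices, centered at $0$. It is a \emph{black $\beta$-frame} if, for every $z\in\R^2$, with probability at least $\beta$ a black circuit in $z+8P$ surrounds $z+P$. It is a \emph{$\beta$-frame} if this holds for each of the two colors.
\end{definition}

\begin{lemma}{\rm[Covering]}\label{L.cover}
Let $P$ be a black $\beta$-frame, and let $S$ be a connected set contained in $\bigcup_{i=1}^n(z_i+P)$, where $z_i\in S$. On an increasing event of probability at least $\beta^n$, there is a connected union of black circuits, each lying in some $z_i+8P$, such that every point of $S$ is surrounded by one of them.
\end{lemma}

\begin{proof}
By Harris' inequality, circuits around all $z_i+P$ exist with probability at least $\beta^n$. Keep those whose interiors are maximal under inclusion. These interiors meet $S$ and cover it, so their intersection graph is connected. Two of them that intersect are not nested, so their boundaries intersect.
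\end{proof}

We call this union a black \emph{cover} of $S$. It meets every path that meets $S$ and is not contained in a translate of $8P$.

\section{Crossing estimates without symmetry}\label{S3}

The goal of this section is the following result.

\begin{proposition}{\rm[Nested frames]}\label{P.frames}
There are $\beta,c>0$ such that, if $R$ is a large integer and $p$ is $R$-critical, then there exist $m\ge c\log R$ and $\beta$-frames $P_1,\dots,P_m$ with
\[
\Lambda_{10D}\subset P_1,\qquad20P_j\subset P_{j+1},\qquad10^4P_m\subset\Lambda_R .
\]
\end{proposition}

We may assume that \emph{each} color crosses $[0,3R]\times[0,R]$ vertically with probability at least $\delta_0$. Indeed, suppose that white does not. Then white crosses $[0,R]\times[0,3R]$ horizontally with probability at least $\delta_0$. So does black, by duality in $[0,R]^2$, and we exchange the axes.

\subsection{Straight crossings}
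Let $n_0$ bound the number of sides of cells that meet a set of diameter $5D$, and let $\eps_0:=1/(100(n_0+3))$. For an integer $h\in[1,R]$, write $\St_h:=\R\times[0,h]$. Let $w(h)$ be the least integer $w\ge1$ such that each color crosses $\St_h$ from $[0,w]\times\{0\}$ with probability at least $1-\eps_0$. The function $w$ is non-decreasing. By considering independent translates of $[0,3R]\times[0,R]$, we get
\begin{equation}\label{wR}
w(R)\le CR .
\end{equation}

\begin{lemma}{\rm[Straight crossings]}\label{L.straight}
Let $W:=(n_0+3)w(h)$ and $U(h):=50W$. There is a rational $s(h)$ with $|s(h)|\le3W$ such that each color crosses
\[
\Pi(h):=\{(x,y):\ 0\le y\le h,\ |x-s(h)y|\le U(h)\}
\]
from bottom to top with probability at least $\frac12$.
\end{lemma}

\begin{proof}
For an integer $n$, let $\gamma(n)$ be the crossing arc of $\St_h$ whose foot is the first to the right of $(n,0)$. It exists almost surely by ergodicity. Let $\Gamma(n)$ be the union of the segment from $(n,0)$ to this foot and of all arcs starting on that segment. The event $\{\Gamma(n)=\Gamma\}$ depends only on the cells meeting $\Gamma$. For curves crossing the strip, write $g\prec g'$ if $g'$ lies to the right of $g$ at distance more than $5D$. This relation is transitive. We write $g+n$ for a horizontal translate.

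\smallskip
\noindent{\bf Step 1.} A deterministic tube.
With probability at least $0.99$, the intervals $[iw(h),(i+1)w(h)]$, $0\le i\le n_0+2$, are the starting places of crossings of alternating colors. Then at least $n_0+1$ crossing arcs separate $\Gamma(0)$ from $\Gamma(W)$. Distinct arcs use distinct sides of cells. Hence $\Gamma(0)$ and $\Gamma(W)$ are at distance more than $5D$, and $\gamma(0)\prec\gamma(W)$.

For sets $\Gamma,\Gamma'$ at such a distance, the events $\{\Gamma(0)=\Gamma\}$ and $\{\Gamma(W)=\Gamma'\}$ are independent. Summing over these pairs, we see that two \emph{independent} copies $\gamma,\gamma'$ of $\gamma(0)$ satisfy $\gamma\prec\gamma'+W$ with probability at least $0.99$. By Markov's inequality, there is a deterministic curve $g$ with
\[
\PP(g\prec\gamma(W))\ge0.9\quad\text{and}\quad\PP(\gamma(-W)\prec g)\ge0.9 .
\]
Since $\gamma(n)$ moves to the right with $n$, translation invariance gives
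\begin{equation}\label{tube}
\PP\big(g-n\prec\gamma(0)\prec g+W\big)\ge0.8\quad\text{for all integers }n\ge W .
\end{equation}
Thus $g\prec g+n$ for all integers $n\ge2W$. So two points of $g$ whose heights differ by at most $1$ have abscissas differing by at most $2W$.

For $y=0,\dots,h$, pick a point $(G(y),y)\in g$. By \eqref{tube} with $n=W$, with probability at least $0.8$ both colors cross the strip inside
\[
\mathcal U:=\{(x,y)\in\St_h:\ |x-G(\lfloor y\rfloor)|\le3W\}.
\]

\smallskip
\noindent{\bf Step 2.} The tube is straight.
Fix integers $t\in[0,h]$ and $n$. With positive probability, black crosses $\mathcal U$ and white crosses $\mathcal U+(n,t)$. These two paths are disjoint, so their crossings of a common substrip cannot exchange their order. Therefore $G(y)-G(y-t)-n$ cannot be larger than $6W$ at one integer $y\in[t,h]$ and smaller than $-6W$ at another. As $n$ is arbitrary, the oscillation of $G(y)-G(y-t)$ is at most $12W+1\le13W$.

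Put $s:=(G(h)-G(0))/h$ and $E(y):=G(y)-G(0)-sy$. Then $|s|\le2W$, $E(0)=E(h)=0$, and
\[
|E(y+t)-E(y)-E(t)|\le13W\quad\text{whenever }y,t\geq0,\ y+t\le h .
\]
Let $E^*:=\max|E|$ be attained at $y$, and let $y':=\min\{y,h-y\}$. Then $|E(y')|\ge E^*-13W$, and so $E^*\ge|E(2y')|\ge2E^*-39W$. Hence $E^*\le39W$, and $|x-G(0)-sy|\le44W$ on $\mathcal U$. It remains to translate by an integer and to replace $s$ by a nearby rational.
\end{proof}

The lemma implies that $w(h)\ge2$ for large $h$. Otherwise white would cross a parallelogram of bounded width and height $h$ with probability at least $\frac12$, while finite energy makes this probability exponentially small in $h$.

\subsection{Construction of the frames}
We say that black \emph{blocks} an interval $I$ in $\St_h$ if no white path crosses $\St_h$ from $I\times\{0\}$. This event is increasing. By duality, it implies that black crosses from side to side every rational parallelogram of height $h$ with base in $I\times\{0\}$. For $3h\le R$, define
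\[
P(h):=\{(x,y):\ |y|\le h/4,\ |x-s(3h)y|\le U(3h)/2\}.
\]

\begin{lemma}\label{L.circuit}
Let $h\ge4$, and let $u$ be an integer with $u\le w(3h)\le Au$. If black blocks $[0,u]$ in $\St_h$ with probability at least $\kappa$, then $P(h)$ is a black $\beta$-frame for some $\beta=\beta(\kappa,A)>0$. The same holds for white.
\end{lemma}

\begin{proof}
Write $s=s(3h)$, $U=U(3h)$ and $P=P(h)$. Require black vertical crossings of $\Pi(3h)\pm(2U,0)$. Require also black side-to-side crossings of the two parts of $\{|x-sy|\le3U\}$ with $y\in[0,h]$ and $y\in[2h,3h]$. The latter are implied by at most $CA$ translates of the blocking event. By Harris' inequality, all four crossings occur with probability at least $\beta(\kappa,A)$.

Their union contains a circuit in $z_0+6P$ surrounding the interior of $z_0+2P$, where $z_0:=(3sh/2,3h/2)$. Since $\Z^2+\frac12P=\R^2$, the lemma follows by translation.
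\end{proof}

Call $h=3^j\leq R$ \emph{regular} if $w(3^ih)\le3^{4i}w(h)$ whenever $i\geq 1$ and $3^ih\le R$. By \eqref{maximal} and \eqref{wR}, at least half of the powers of $3$ in $[1,R]$ are regular.

\begin{lemma}{\rm[Frames for both colors]}\label{L.both}
There are $\beta>0$ and a power $H$ of $3$ such that $P(Hh)$ is a $\beta$-frame whenever $h$ is large and regular and $3Hh\le R$.
\end{lemma}

\begin{proof}
Let $u:=w(h)\ge2$. By minimality, one color, say black, blocks $[0,u-1]$ in $\St_h$ with probability at least $\eps_0$. Hence it blocks $[0,u]$ in $\St_h$, and in every higher strip, with probability at least $\eps_0^2$. By Lemma \ref{L.circuit}, $P(h)$ is a black $\beta_1$-frame with $\beta_1$ independent of $H$. We will choose $H$ so that
\begin{equation}\label{whiteblocks}
\text{white blocks $[0,u]$ in $\St_{Hh}$ with probability at least $c(H)>0$.}
\end{equation}
Lemma \ref{L.circuit} at height $Hh$ then applies to both colors and finishes the proof.

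Since $w(Hh)\le H^4u$, white crosses $\St_{Hh}$ from $[0,u]\times\{0\}$ with probability at least $q:=H^{-4}/2$. Put $\kappa:=q/(4H)$. For $t=1,\dots,H$, let $X_t$ be the set of $x$ such that a white path in $\St_{th}$ joins $[0,u]\times\{0\}$ to $(x,th)$. Let $x_t$ be the largest integer such that $X_t$ meets $[x_t,\infty)$ with probability at least $\kappa$.

Suppose that, for some $t$, the set $X_t$ meets $(-\infty,x_t-3u]$ with probability at least $\kappa$. Translate this event by $(2u,0)$ and apply Harris' inequality. With probability at least $\kappa^2$, white crosses $\St_{th}$ both from $[0,u]$ to $[x_t,\infty)$ and from $[2u,3u]$ to $(-\infty,x_t-u]$. These paths intersect, so white blocks $[u,2u]$. This gives \eqref{whiteblocks}.

Suppose that there is no such $t$. Then, with probability at least $q-2H\kappa=q/2$, a white crossing of $\St_{Hh}$ visits all the segments $[x_t-3u,x_t+1]\times\{th\}$. Each segment lies in a translate of $P(h)$, and a black circuit around this translate prevents the visit. The circuit events for $t=5,10,15,\dots$ are independent. Hence
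\[
H^{-4}/4\le(1-\beta_1)^{\lfloor H/5\rfloor-1},
\]
which fails once $H$ is fixed large enough.
\end{proof}

\begin{lemma}\label{L.nested}
Let $P$ be a $\beta$-frame contained in $\{|y|\le\ell\}$, with $\ell\ge D$. Suppose that black crosses $\Pi':=\{0\le y\le h',\ |x-x_0-s'y|\le U'\}$ vertically with probability at least $\delta_0$. If $h'\ge C(\beta)\ell$, then $|x-s'y|\le10^{-5}U'$ on $P$.
\end{lemma}

\begin{proof}
Suppose that the bound fails at a point $e\in P$. For $z$ on the center line of $\Pi'$, at vertical distance more than $10^6\ell$ from its ends, the segment $z+[-10^5,10^5]e$ separates the top of $\Pi'$ from the bottom. By Lemma \ref{L.cover}, the segment has a white cover with probability at least $c(\beta)$, and this excludes the black crossing. There are $ch'/\ell$ independent events of this kind. So $\delta_0\le(1-c(\beta))^{ch'/\ell}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P.frames}]
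Lemma \ref{L.both} gives at least $c\log R$ frames $P(Hh)$, each containing $\Lambda_{1/2}$. Lemma \ref{L.nested} with $\Pi'=\Pi(3Hh')$ shows that $20P(Hh)\subset P(Hh')$ when $h'\ge Ch$. With $\Pi'=[0,3R]\times[0,R]$, it shows that $10^4P(Hh)\subset\Lambda_R$ when $Ch\le R$. We keep one frame out of every $C$, and discard a bounded number at both ends.
\end{proof}

\subsection{Location of the critical surface}
The next statement is of a known type (see the discussion in \cite[Section 1]{BR}). We derive it here for completeness.

\begin{proposition}\label{P.sharp}
We have $\Sigma=(0,1)^k\setminus(\Ph_+\cup\Ph_-)$, so points of $\Sigma$ are $R$-critical for every $R$. If $p\in\Sigma$, $t>0$ and $p\pm t\one\in(0,1)^k$, then $p\pm t\one\in\Ph_\pm$.
\end{proposition}

\begin{proof}
Let $\Sigma'$ be the complement of $\Ph_+\cup\Ph_-$. Suppose that $p\in\Sigma'$ and $p+t\one\notin\Ph_+$. By monotonicity, the segment between them lies in $\Sigma'$. Proposition \ref{P.frames} provides $c\log R$ independent chances for a white circuit around a cell. So, uniformly on the segment, a black path joins a given cell to distance $R$ with probability at most $R^{-c}$.

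Let $P$ be a $\beta$-frame for $p$ containing $\Lambda_\ell$, and let $E_z$ be the event that a black circuit in $z+8P$ surrounds $z+P$. A pivotal cell for $E_z$ is the starting point of a black path of diameter at least $\ell/2$. By \eqref{talagrand} and Russo's formula, $\PP_{p+t\one}(E_z)\to1$ as $\ell\to\infty$, uniformly in $z$. The block argument of Lemma \ref{L.finite}, with translates of $P$ as blocks, shows that white connections decay exponentially at $p+t\one$. Hence $p+t\one\in\Ph_+$, a contradiction. The case of $p-t\one$ is symmetric.

Black percolates on the open set $\Ph_+$ and does not percolate on the open set $\Ph_-$. Every point of $\Sigma'$ is a limit of points of both. Thus $\Sigma=\Sigma'$.
\end{proof}

\section{Estimates at one scale}\label{S4}

Let $p$ be $R$-critical, take $P_1,\dots,P_m$ from Proposition \ref{P.frames}, and put $Q_j:=100P_j$. Call $j$ \emph{tempered} if
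\[
\area(P_j)\le C_1^i\area(P_{j-i})\quad\text{for all }1\le i<j .
\]
Since $\log(\area P_m/\area P_1)\le Cm$, \eqref{maximal} allows us to fix $C_1$ so that at most $m/100$ indices are not tempered.

In this section $j$ is tempered and large, and $Q:=Q_j$. We use linear coordinates in which $Q=[-1,1]^2$, and measure distances in these coordinates. Cells then have diameter at most $20^{-j}$. By Cramer's rule,
\[
\tfrac1{200}C_1^{-i}Q\subset P_{j-i}\subset\tfrac1{100}20^{-i}Q .
\]
Using the frames $P_{j-i}$, we obtain the following for every $\eta\in(0,\frac1{10}]$ and $j\ge j(\eta)$.
\begin{itemize}
\item[(C)] For either color, a connected set $S\subset20Q$ has an \emph{$\eta$-cover} with probability at least $c(\eta)>0$. By this we mean the cover of Lemma \ref{L.cover} for a frame $P$ with $8P\subset\eta Q$.
\item[(D)] A path of one color joins $z+2\eta Q$ to $\partial(z+\frac14Q)$ with probability at most $\eps(\eta)$, where $\eps(\eta)\to0$ as $\eta\to0$.
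\end{itemize}
The functions $c(\eta)$ and $\eps(\eta)$ depend only on the tiling.

An \emph{outer condition} is a family of events $O(S)$, indexed by polygons $S\subset20Q_m$, of one of two kinds.
\begin{itemize}
\item[(i)] $O(S)=\Arm(S,\Lambda_r)$, where $r\ge R$ and $\Lambda_r$ refers to the original coordinates.
\item[(ii)] On the torus $\R^2/n\Z^2$ with $n\ge3R$, the event $O(S)$ is that a non-contractible black circuit exists when $S$ is painted black, but not when $S$ is painted white.
\end{itemize}
In both cases $O(S)$ depends only on the colors outside $S$, and it increases with $S$. For a cell $\sigma\subset\operatorname{int}S$ we have $O(\sigma)\subset\Arm(\sigma,S)$. In case (ii), this holds because a circuit through $\sigma$ could otherwise be rerouted inside $S\setminus\sigma$.

\subsection{Gates}
Let $T_1:=[4,12]\times[-1,1]$, and let $T_2,T_3,T_4$ be its successive rotations by $\pi/2$. We call them \emph{corridors}. By \emph{color $i$} we mean black for odd $i$ and white for even $i$. Let $A:=9Q\setminus\operatorname{int}(7Q)$ be the \emph{ring}, and let $\zeta$ denote the configuration on the cells meeting $A$.

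\begin{definition}
The configuration $\zeta$ is a \emph{gate} if $A$ has exactly four crossing arcs and, for each $i$, the conditional probability given $\zeta$ that color $i$ crosses $T_i$ lengthwise is at least $c_0$.
\end{definition}

The constant $c_0$ is fixed in the next lemma. On a gate, exactly two black clusters $Y,Y'$ of $A$ cross $A$. They contain the crossings of $T_1\cap A$ and $T_3\cap A$, respectively. Let $J$ be the event that a black path in $9Q$ joins $Y$ to $Y'$. A cell $\sigma\subset\operatorname{int}(7Q)$ is pivotal for $J$ if and only if $\Arm(\sigma,9Q)$ holds.

\begin{lemma}{\rm[Gates]}\label{L.gate}
For a suitable $c_0>0$, the configuration $\zeta$ is a gate with probability at least $c_0$. On a gate, for every outer condition and every cell $\sigma\subset Q$,
\begin{equation}\label{factor}
O(\sigma)=\Arm(\sigma,9Q)\cap O(7Q),
\end{equation}
and the two events on the right are independent given $\zeta$.
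\end{lemma}

\begin{proof}
\noindent{\bf Step 1.} Existence.
All covers in this step are $\frac1{10}$-covers. Let $A_1:=A\cap\{x\geq-1,\ y\ge-1\}$. Its \emph{black end} is $[7,9]\times\{-1\}$ and its \emph{white end} is $\{-1\}\times[7,9]$. Let $E_1$ be the event that some crossing arc of $A$ in $A_1\cap\{2<y<6\}$ has its black side joined by black to the black end, and its white side joined by white to the white end, within $A_1$. We claim that $\PP(E_1)\ge c$.

There is at most one crossing arc $\gamma$ in $A_1$ whose side facing the black end is black and is joined to that end by a black path in $A_1$. It exists and lies in $\{2<y<6\}$ if $\{8\}\times[-2,4]$ and $[6,10]\times\{3\}$ have black covers and $[6,10]\times\{5\}$ has a white cover. This has probability at least $c$.

Reveal the cells meeting the closed part of $A_1$ between the black end and $\gamma$. By (C), with probability at least $c$, an independent copy has a white path joining the two ends of $A_1$ close to $\partial(8Q)$. Follow it from the white end until it first touches a revealed cell. That cell borders $\gamma$ on its white side. The claim follows.

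Define $A_i$ and $E_i$ for $i=2,3,4$ by rotation, exchanging the colors at each turn. Condition on the cells that meet no corridor. The events $E_i$, and the lengthwise crossings of $T_i$ by color $i$, are preserved when a cell meeting some $T_l$ is given color $l$. So Harris' inequality applies to them. Moreover, the conditional probabilities of the four $E_i$ depend on disjoint sets of cells. Hence all eight events occur with probability at least some $2c_0>0$.

When they occur, consecutive arcs among the four given by the $E_i$ are joined in $A$ by a path of one color. So there is no other crossing arc. It follows that $\zeta$ is a gate with probability at least $c_0$.

\smallskip
\noindent{\bf Step 2.} Factorization.
Every black crossing of $A$ lies in $Y\cup Y'$. In case (i), $O(\sigma)$ says that $Y$ and $Y'$ are both joined to $\sigma$, are both joined to $\partial\Lambda_r$, and are not joined to each other in $\Lambda_r\setminus\sigma$. A black path which meets $Y\cup Y'$ only at its endpoints does not cross $A$. So it lies in $9Q$ or outside $\operatorname{int}(7Q)$, and the conditions split into the two events in \eqref{factor}.

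In case (ii), fix the colors outside $\operatorname{int}(7Q)$. The black connections in $9Q$ between points of $\partial(9Q)$ then depend only on whether $J$ holds. Therefore the existence of a non-contractible black circuit is a non-decreasing function of $1_J$. This function is non-constant exactly on $O(7Q)$, which gives \eqref{factor}.

Finally, the only cells on which both events depend are those meeting $A$.
\end{proof}

\subsection{Extension of arms}
We consider two annuli, each with a \emph{source} and a \emph{target} boundary. The inner annulus has source $\partial(2Q)$ and target $\partial(3Q)$. The outer annulus has source $\partial(14Q)$ and target $\partial(13Q)$. The \emph{target side} is the component of the complement of the target that contains $A$. A \emph{tip} is the endpoint on the target of a crossing arc.

\begin{lemma}\label{L.tips}
For $j\ge j(\eta)$, in either annulus, the probability that two tips are within distance $\eta$ is at most $C\eps(\eta)$.
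\end{lemma}

\begin{proof}
For a point $z$ at which a side of a cell meets the target, let $E_z$ be the event that an arc starts at $z$ and reaches distance $\frac13$ from $z$. Let $\gamma_z$ be this arc, stopped at that distance.

We first show that $\sum_z\PP(E_z)\le C$. It suffices to sum over $z$ in a square $z_0+\frac1{200}Q$. A chain of black cells joins this square to $\partial(z_0+\frac14Q)$ with probability at most $1-\beta$. By the BK inequality, the maximal number of disjoint chains has mean at most $1/\beta$. By Menger's theorem, some set of that many cells meets every chain. Each $\gamma_z$ borders one of these cells, and each cell borders a bounded number of the $\gamma_z$. This proves the bound.

Now let $z,z'$ be tips within distance $\eta$. Stop the arc from $z'$ on $\partial(z+\frac13Q)$, and extend it from $z'$ by a radial segment on the target side. The resulting curve cuts $z+\frac13Q$ into two parts, and one of them contains $\gamma_z$. The lining of the arc in the other part contains a path of one color from $z+2\eta Q$ to $\partial(z+\frac14Q)$. Since cells are much smaller than $\eta$, the cells of this path avoid the radial segment, and so they do not meet $\gamma_z$. Given the cells meeting $\gamma_z$, such a path has probability at most $\eps(\eta)$ by (D). We conclude by summing over $z$.
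\end{proof}

\begin{lemma}{\rm[Extension to a gate]}\label{L.extend}
For every $\delta>0$ there is $c(\delta)>0$ such that the following holds for tempered $j\ge j(\delta)$. For every gate $\zeta$, every cell $\sigma\subset Q$, every configuration $\xi$ on the cells meeting $Q$, and every outer condition,
\begin{align}
\PP\big(\Arm(\sigma,9Q)\mid\xi,\zeta\big)&\ge c(\delta)\Big[\PP\big(\Arm(\sigma,3Q)\mid\xi\big)-\tfrac\delta2\Big],\label{inner}\\
\PP\big(O(7Q)\mid\zeta\big)&\ge c(\delta)\Big[\PP\big(O(13Q)\big)-\tfrac\delta2\,\PP\big(O(15Q)\big)\Big].\label{outer}
\end{align}
\end{lemma}

\begin{proof}
We use the inner annulus for \eqref{inner} and the outer one for \eqref{outer}. Choose $\eta$ so that the probability in Lemma \ref{L.tips} is at most $\delta/2$. The inner annulus is independent of $\xi$, and the outer one is independent of $O(15Q)$. So each bracket is a lower bound for the probability that the tips are $\eta$-separated and that $\Arm(\sigma,3Q)$, resp.\ $O(13Q)$, holds.

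\smallskip
\noindent{\bf Step 1.} Petals.
Let $\Gamma$ be the union of the source and of all arcs of the annulus that start on the source. Let $\Omega$ be the component of the complement of $\Gamma$ which contains the target side. Reveal all cells that are not contained in $\Omega$. The revealed data are independent of $\zeta$.

The tips cut the target into intervals. Each interval $I$ borders one component $V_I$ of the open annulus minus $\Gamma$, and $\Omega$ is the union of the target side and the sets $I\cup V_I$. No interface enters $V_I$ through $\partial V_I\setminus I$. Hence this part of the boundary is lined, from inside $V_I$, by a connected set of one color. We call it the \emph{petal} of $I$. Petals alternate in color. If there are no tips, there is a single petal.

\smallskip
\noindent{\bf Step 2.} Four groups of petals.
We select four groups of petals in cyclic order, group $i$ having color $i$, using only the revealed data. They will have the following property:
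\begin{equation}\label{groups}
\begin{gathered}
\text{the required event holds if, for each $i$, all petals of group $i$}\\
\text{are joined by color $i$ to a crossing of $T_i\cap A$ of color $i$.}
\end{gathered}
\end{equation}
The connections are to lie in $\Omega\cap9Q$ for \eqref{inner}, and in $\Omega\setminus\operatorname{int}(7Q)$ for \eqref{outer}.

For \eqref{inner}, follow four alternating arms from $\sigma$ until they first enter $\Omega$. By planarity, they reach four distinct petals of alternating colors. So the revealed data exhibit four such petals, each joined to $\sigma$ by its own color. We take them as the groups. For \eqref{outer} in case (i), we do the same with arms from $\partial\Lambda_r$.

In case (ii), list the petals in cyclic order as $B_1,B_1',\dots,B_l,B_l'$, where the $B_i$ are black. Black connections in $\Omega$ define a partition of the black petals. Since $\Omega$ lies in a disc, excursions of a circuit in $\Omega$ can be rerouted without changing its homotopy class. Thus, given the revealed data, the existence of a non-contractible black circuit is an increasing function of this partition. On $O(13Q)$ this function is not constant. So there is $n<l$ such that joining $B_1,\dots,B_n$ alone creates no such circuit, while joining $B_1,\dots,B_{n+1}$ does. Take the groups
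\[
\{B_1,\dots,B_n\},\quad\{B_n'\},\quad\{B_{n+1}\},\quad\{B_{n+1}',\dots,B_l'\}.
\]
Suppose that they are joined to the corridors. Painting $7Q$ black joins $B_1,\dots,B_{n+1}$. Painting it white joins $B_n',\dots,B_l'$, which isolates each of $B_{n+1},\dots,B_l$ in $\Omega$. This proves \eqref{groups}.

\smallskip
\noindent{\bf Step 3.} The connections.
Assume that the tips are $\eta$-separated, so that there are at most $C/\eta$ petals. For each selected petal, with interval $I$ and in group $i$, draw a route $S_I$ as follows. It crosses $T_i$ widthwise on $\partial(5Q)$, resp.\ $\partial(11Q)$. It then runs on the target side to the midpoint of $I$, continues radially to the middle curve of the annulus, and goes once around that curve.

The groups and the corridors have the same cyclic order. Hence there is $\eta'=\eta'(\eta)>0$ for which the routes can be chosen with two properties. First, $S_I$ stays at distance $10\eta'$ from the ring, from the source, and from the part of the target outside $I$. Second, on the closed target side, routes stay at distance $10\eta'$ from the routes and corridors of the other groups. We take $j$ so large that cells are much smaller than $\eta'$.

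Fix $i$ and take an independent copy of the configuration, conditioned on $\zeta$. By (C), the definition of a gate and Harris' inequality, with probability at least $c_0c(\eta')^{C/\eta}$ the color $i$ crosses $T_i$ and gives an $\eta'$-cover of every route of group $i$. The cover of $S_I$ meets the part of this crossing between $\partial(4Q)$ and $\partial(9Q)$, resp.\ between $\partial(7Q)$ and $\partial(12Q)$. It also meets the crossing arcs in $\Gamma$.

Follow a path in the cover from the corridor crossing until it first touches a revealed cell. Until then, the path can cross the target only in $I$. So it stays in the union of the target side and $I\cup V_I$. The cell that it touches therefore borders $\Gamma$ from $V_I$, and belongs to the petal of $I$.

Apart from cells meeting the ring, the unrevealed cells used by group $i$ meet $T_i$, or lie near its routes on the target side, or lie in its sets $V_I$. These families of cells are disjoint for different $i$. We may therefore read their colors from four independent copies. The connections in \eqref{groups} then occur with conditional probability at least $c(\delta)$, which proves the lemma.
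\end{proof}

\subsection{A polynomial lower bound}

\begin{lemma}\label{L.poly}
There are integers $C_2,C_3$ such that $|a(r,p)|\ge r^{-C_3}$ whenever $r$ is large and $p$ is $r^{C_2}$-critical.
\end{lemma}

\begin{proof}
Take $R:=r^{C_2}$ and a tempered $j\ge m/2$. If $C_2$ is large enough, then $\Lambda_{2r}\subset Q$. Let $\zeta$ be a gate. Black crossings of $T_1$ and $T_3$, together with a black cover of $\partial(5Q)$, imply $J$. The corresponding white events imply that $J$ fails. Hence $c\le\PP(J\mid\zeta)\le1-c$.

Apply \eqref{poincare} conditionally on $\zeta$, and average over gates. This gives
\[
c\le\sum_{\sigma\subset\operatorname{int}(7Q)\text{ free}}\PP(\Arm(\sigma,9Q))\le CR^2|a(r,p)|,
\]
because $z+\Lambda_r\subset9Q$ for each cell $\sigma=\sigma_i+z$ in the sum.
\end{proof}

\section{Regularity of the critical surface}\label{S5}

\subsection{Iteration}
To an outer condition $O$ we associate the vector $\pi\in\R^k$ with $\pi_i:=\PP(O(\sigma_i))$. We show that the direction of $\pi$ hardly depends on $O$.

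\begin{proposition}{\rm[Ratio estimate]}\label{P.ratio}
For every $M\ge1$ there is $\lambda\in(0,1)$, depending only on $M$ and the tiling, such that the following holds for large $R$. If $p$ is $R$-critical and $O,O'$ are outer conditions with $|\pi|,|\pi'|\ge R^{-M}$, then
\[
\left|\frac\pi{|\pi|}-\frac{\pi'}{|\pi'|}\right|\le R^{-\lambda}.
\]
\end{proposition}

\begin{proof}
Constants in this proof may depend on $M$. It suffices to show that
\begin{equation}\label{goal}
|v\cdot\pi'|\le CR^{-c}|\pi'|\quad\text{for all }v\in[-1,1]^k\text{ with }v\cdot\pi=0 .
\end{equation}
Indeed, we can then take for $v$ the $i$-th basis vector minus $(\pi_i/|\pi|)\one$.

Since $m\ge c\log R$, we can fix $\delta=\delta(M)>0$ so that the following holds.
\begin{equation}\label{count}
\begin{gathered}
\text{A monotone sequence with values in $[R^{-3M-3},k]$ changes}\\
\text{by a factor larger than $1/\delta$ in at most $m/100$ steps.}
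\end{gathered}
\end{equation}
We call a sequence \emph{steady} at $j$ if the step from $j$ to $j+1$ is not one of these. We call $j<m$ \emph{admissible} if it is tempered and $j\ge j(\delta)$. For large $R$, all but $m/50$ indices are admissible.

\smallskip
\noindent{\bf Step 1.} A Harnack inequality.
A \emph{state} at level $j$ is a pair $(i,\xi)$, where $\xi$ is a configuration on the cells meeting $Q_j$ for which $\Arm(\sigma_i,Q_j)$ holds. For a measure $\mu$ on these states, let $|\mu|$ be its total mass. Let $\mu\mathsf K$ be the measure at level $j+1$ obtained by sampling the additional cells and discarding the outcomes where $\Arm(\sigma_i,Q_{j+1})$ fails. Set
\[
\psi_j(i,\xi):=\PP(O(\sigma_i)\mid\xi)\quad\text{and}\quad o_j:=\PP(O(2Q_j)),
\]
and define $\psi_j',o_j'$ from $O'$ in the same way. Then $\mu(\psi_j)=(\mu\mathsf K)(\psi_{j+1})$ and $\psi_j\le o_j$. The sequence $o_j$ is non-decreasing, and $o_1\ge|\pi|/k$.

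Let $j$ be admissible and let $\zeta$ be a gate at scale $j$. Put
\[
f_\mu(\zeta):=\int\PP(\Arm(\sigma_i,9Q_j)\mid\xi,\zeta)\,d\mu(i,\xi),\qquad g(\zeta):=\PP(O(7Q_j)\mid\zeta).
\]
By \eqref{factor}, the states at level $j+1$ with ring configuration $\zeta$ contribute
\begin{equation}\label{contribution}
\PP(\zeta)\,f_\mu(\zeta)\,g(\zeta)
\end{equation}
to $(\mu\mathsf K)(\psi_{j+1})$. The same holds for $O'$, with the same $f_\mu$. Lemma \ref{L.extend} gives
\begin{equation}\label{fg}
f_\mu(\zeta)\ge c|\mu|\ \text{ if }|\mu\mathsf K|\ge\delta|\mu|,\qquad g(\zeta)\ge co_j\ \text{ if }o_j\ge\delta o_{j+1}.
\end{equation}
When both conditions hold, summing \eqref{contribution} over gates yields
\begin{equation}\label{harnack}
c|\mu|o_j\le\mu(\psi_j)\le|\mu|o_j .
\end{equation}

\smallskip
\noindent{\bf Step 2.} Gain at a gate.
Let $\nu_j$ give the state $(i,\xi)$ the weight $\PP(\xi)$. Then $\nu_{j+1}=\nu_j\mathsf K$, $\nu_j(\psi_j)=|\pi|$ and $\nu_j(\psi_j')=|\pi'|$. Let $\mu_1^\pm$ give $(i,\xi)$ the weight $\max\{\pm v_i,0\}\PP(\xi)$.

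If $j$ is not admissible, set $\mu_{j+1}^\pm:=\mu_j^\pm\mathsf K$. Otherwise write $f_\pm:=f_{\mu_j^\pm}$ and, with the convention $0/0=0$, set
\[
\mu_{j+1}^\pm:=\Big(1-1_{\{\zeta\text{ is a gate}\}}\frac{\min\{f_+(\zeta),f_-(\zeta)\}}{f_\pm(\zeta)}\Big)\,\mu_j^\pm\mathsf K .
\]
In both cases $|\mu_{j+1}^\pm|\le|\mu_j^\pm\mathsf K|\le|\mu_j^\pm|$. By \eqref{contribution}, the two removed parts have equal integrals against $\psi_{j+1}$, and also against $\psi_{j+1}'$. Hence, for all $j$,
\begin{equation}\label{invariant}
\mu_j^+(\psi_j)=\mu_j^-(\psi_j)=:d_j\quad\text{and}\quad\mu_j^+(\psi_j')-\mu_j^-(\psi_j')=v\cdot\pi' .
\end{equation}
The sequence $d_j$ is non-increasing, and $d_1\le|\pi|$. If $j$ is admissible and $|\mu^+|$, $|\mu^-|$ and $o$ are steady at $j$, then \eqref{fg} gives
\begin{equation}\label{gain}
d_j-d_{j+1}=\EE\big[1_{\{\zeta\text{ is a gate}\}}\min\{f_+,f_-\}\,g\big]\ge c\min\{|\mu_j^+|,|\mu_j^-|\}\,o_j\ge cd_j .
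\end{equation}

\smallskip
\noindent{\bf Step 3.} Counting the scales.
If $|\mu_m^+|+|\mu_m^-|\le R^{-M-1}$, then \eqref{goal} follows from \eqref{invariant}. So we may assume, say, that $|\mu_m^+|\ge R^{-M-1}/2$. Then \eqref{count} applies to the sequences $|\mu_j^+|$, $|\nu_j|$, $o_j$ and $o_j'$.

Choose an admissible $j_1\ge0.9m$ at which $|\mu^+|$ and $o$ are steady. By \eqref{harnack},
\[
|\mu_{j_1}^-|\ge d_{j_1}\ge c|\mu_{j_1}^+|o_{j_1}\ge R^{-3M-3}.
\]
So \eqref{count} also applies to $|\mu_j^-|$ for $j\le j_1$. Call $j<j_1$ \emph{good} if it is admissible and all five sequences are steady at $j$. At most $m/10$ indices below $j_1$ are not good.

Fix a good $j\ge m/2$. By \eqref{gain}, $d_j\le(1-c)^{m/3}|\pi|\le R^{-c}|\pi|$. We now apply \eqref{invariant}, then \eqref{harnack} to $\mu_j^\pm$, and finally \eqref{harnack} to $\nu_j$ with both outer conditions:
\[
|v\cdot\pi'|\le(|\mu_j^+|+|\mu_j^-|)\,o_j'\le Cd_j\frac{o_j'}{o_j}\le CR^{-c}|\pi|\frac{o_j'}{o_j}\le CR^{-c}|\nu_j|\,o_j'\le CR^{-c}|\pi'| .
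\]
This is \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{s.proof}
Take $\lambda$ from Proposition \ref{P.ratio} with $M:=\max\{2C_3,5C_2\}$. It depends only on the tiling.

\smallskip
\noindent{\bf Step 1.} The vector $N$.
We claim that, for large $r$,
\begin{equation}\label{cauchy}
|N^r(p)-N^{r'}(p)|\le2r^{-\lambda}\quad\text{if $r'\ge r$ and $p$ is $(r')^{C_2}$-critical.}
\end{equation}
If $r'\le r^2$, then $|a(r,p)|,|a(r',p)|\ge r^{-M}$ by Lemma \ref{L.poly}. Proposition \ref{P.ratio} with $R=r$ then gives the bound $r^{-\lambda}$. The general case follows by summing along $r,r^2,r^4,\dots$. By Proposition \ref{P.sharp}, $N$ exists on $\Sigma\cap\K$, and $|N^r-N|\le2r^{-\lambda}$ there.

Each $a_i(r,\cdot)$ is the probability of an event depending on at most $Cr^2$ cells. So $|\nabla a_i|\le C(\K)r^2a_i$ on $\K$, and
\begin{equation}\label{lip}
|N^r(p)-N^r(q)|\le C(\K)r^2|p-q|\quad\text{for }p,q\in\K .
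\end{equation}
For $p,q\in\Sigma\cap\K$ we get $|N(p)-N(q)|\le4r^{-\lambda}+C(\K)r^2|p-q|$. Choosing $r$ of order $|p-q|^{-1/(2+\lambda)}$ proves both estimates of the theorem, with
\[
\alpha:=\lambda/(2+\lambda).
\]

\smallskip
\noindent{\bf Step 2.} Approximate critical surfaces.
Let $F_n(p)$ be the probability that the torus $\R^2/n\Z^2$ contains a non-contractible black circuit. If it contains none, then it contains a white one. Hence, by Lemma \ref{L.finite}, $e_b(r)<\delta_0$ implies $F_n\le Cn^2e^{-cn/r}$, and $e_w(r)<\delta_0$ implies $1-F_n\le Cn^2e^{-cn/r}$. In particular, $F_n\to0$ on $\Ph_-$ and $F_n\to1$ on $\Ph_+$.

Let $n$ be large, and let $p\in\K$ satisfy $F_n(p)=\frac12$. The same bounds show that $p$ is $\sqrt n$-critical. By Russo's formula, $\nabla F_n=n^2\pi$, where $\pi$ is the vector of the outer condition (ii). By \eqref{poincare}, $|\pi|\ge1/(4n^2)$.

Put $r_n:=\lfloor n^{1/(2C_2)}\rfloor$. Then $|\pi|,|a(r_n,p)|\ge r_n^{-M}$. Proposition \ref{P.ratio} with $R=r_n$, together with \eqref{cauchy}, gives
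\begin{equation}\label{normal}
\left|\frac{\nabla F_n(p)}{|\nabla F_n(p)|}-N^r(p)\right|\le3r^{-\lambda}\quad\text{for all large }r\le r_n .
\end{equation}

\smallskip
\noindent{\bf Step 3.} Passage to the limit.
Let $p^0\in\Sigma$ be an interior point of $\K$. Take $t>0$ small, and let $B:=\{z\in\one^\perp:|z|<t/2\}$. By Proposition \ref{P.sharp} and monotonicity, $p^0+B\pm t\one\subset\Ph_\pm$. Moreover, for each $z\in B$ there is exactly one $\varphi(z)\in(-t,t)$ with
\[
p(z):=p^0+z+\varphi(z)\one\in\Sigma .
\]
On $\{F_n=\frac12\}$ we have $\one\cdot\nabla F_n=|\nabla F_n|>0$. So, for large $n$, there is also exactly one $\varphi_n(z)\in(-t,t)$ such that $F_n=\frac12$ at $p_n(z):=p^0+z+\varphi_n(z)\one$. By Step 2, $\varphi_n\to\varphi$ pointwise. By the implicit function theorem, $\varphi_n$ is smooth and
\begin{equation}\label{implicit}
\partial_v\varphi_n(z)=-v\cdot\frac{\nabla F_n(p_n(z))}{|\nabla F_n(p_n(z))|}\quad\text{for }v\in\one^\perp .
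\end{equation}
Thus the functions $\varphi_n$ and $\varphi$ are uniformly Lipschitz. By \eqref{normal} and \eqref{lip}, for every large $r$,
\[
\limsup_{n\to\infty}\left|\frac{\nabla F_n(p_n(z))}{|\nabla F_n(p_n(z))|}-N(p(z))\right|\le5r^{-\lambda}.
\]
Hence $\partial_v\varphi_n(z)\to-v\cdot N(p(z))$ for every $z\in B$. By Step 1, the limit is a $C^\alpha$ function of $z$. Integrating along segments and using dominated convergence, we conclude that
\[
\varphi\in C^{1,\alpha}(B)\quad\text{and}\quad\partial_v\varphi(z)=-v\cdot N(p(z)).
\]
Since $N\cdot\one=1$, the tangent vectors $v+(\partial_v\varphi)\one$ are orthogonal to $N$. This completes the proof.\qed

\section{Mixed percolation and periodic modulations}\label{S6}

\begin{proof}[Proof of Theorem \ref{T2}]
Use the tiling by discs, ribbons and faces described in the introduction.

For (1), let $E\subset\R^k$ be the plane on which all site parameters agree and all bond parameters agree. It contains $\one$. By Proposition \ref{P.sharp}, the critical curve is $\Sigma\cap E$. Near any of its points, it is the graph of the function $\varphi$ of Subsection \ref{s.proof}, restricted to the line $E\cap\one^\perp$. So it is $C^{1,\alpha}$.

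For (2), rescale the square lattice so that $b$ is $\Z^2$-periodic, and regard $b$ as a vector in $\one^\perp$. With $p^0:=t_c(0)\one$, we have
\[
t_c(\eps)=t_c(0)+\varphi(\eps b)\quad\text{for small }\eps .
\]
The point $p_n(0)$ is a multiple of $\one$. At such a point, the measure and the event defining $F_n$ are invariant under the translations and quarter turns of the discrete torus. These act transitively on the sites and on the bonds. So $\nabla F_n(p_n(0))$ is a multiple of $\one$, and \eqref{implicit} gives $\nabla\varphi_n(0)=0$. Letting $n\to\infty$, we get $\nabla\varphi(0)=0$. Since $\varphi(0)=0$ and $\varphi\in C^{1,\alpha}$, it follows that $|\varphi(\eps b)|\le C|\eps|^{1+\alpha}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} M.~Aizenman and G.~Grimmett.
Strict monotonicity for critical points in percolation and ferromagnetic models.
{\em J. Stat. Phys.}, 63:817--835, 1991.

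\bibitem{Beffara} V.~Beffara.
Is critical 2D percolation universal?
In {\em In and Out of Equilibrium 2}. Birkh\"auser, 2008. arXiv:0708.3908.

\bibitem{BR} B.~Bollob\'as and O.~Riordan.
Percolation on self-dual polygon configurations.
In {\em An Irregular Mind}. Springer, 2010. arXiv:1001.4674.

\bibitem{Caf} L.~A. Caffarelli.
A Harnack inequality approach to the regularity of free boundaries. Part I: Lipschitz free boundaries are $C^{1,\alpha}$.
{\em Rev. Mat. Iberoam.}, 3:139--162, 1987.

\bibitem{CS} L.~Chayes and R.~H. Schonmann.
Mixed percolation as a bridge between site and bond percolation.
{\em Ann. Appl. Probab.}, 10:1182--1196, 2000.

\bibitem{CEL} D.~Cordero-Erausquin and M.~Ledoux.
Hypercontractive measures, Talagrand's inequality, and influences.
In {\em Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2050. Springer, 2012.

\bibitem{CLS} R.~G. Couto, B.~N.~B. de~Lima, and R.~Sanchis.
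Anisotropic percolation on slabs. arXiv:1309.1118, 2013.

\bibitem{DGLZ} H.~Du, Y.~Gao, X.~Li, and Z.~Zhuang.
Sharp asymptotics for arm probabilities in critical planar percolation. arXiv:2205.15901, 2022.

\bibitem{DM} H.~Duminil-Copin and I.~Manolescu.
Planar random-cluster model: scaling relations.
{\em Forum Math. Pi}, 10:e23, 2022.

\bibitem{DTT} H.~Duminil-Copin, V.~Tassion, and A.~Teixeira.
The box-crossing property for critical two-dimensional oriented percolation.
{\em Probab. Theory Related Fields}, 171:685--708, 2018.

\bibitem{GPS} C.~Garban, G.~Pete, and O.~Schramm.
Pivotal, cluster, and interface measures for critical planar percolation.
{\em J. Amer. Math. Soc.}, 26:939--1024, 2013.

\bibitem{GMM} L.~Gassmann, I.~Manolescu, and M.~Mohanarangan.
Generic arm separation for planar percolation models. arXiv:2611.26458, 2026.

\bibitem{Grim} G.~Grimmett.
{\em Percolation}. Springer, second edition, 1999.

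\bibitem{GM} G.~Grimmett and I.~Manolescu.
Bond percolation on isoradial graphs: criticality and universality.
{\em Probab. Theory Related Fields}, 159:273--327, 2014.

\bibitem{HM} O.~Henry and P.~M\"orters.
Sharp phase transition for percolation with short-range dependencies. arXiv:2607.14993, 2026.

\bibitem{Kbook} H.~Kesten.
{\em Percolation Theory for Mathematicians}. Birkh\"auser, 1982.

\bibitem{K87} H.~Kesten.
Scaling relations for 2D-percolation.
{\em Comm. Math. Phys.}, 109:109--156, 1987.

\bibitem{KST} L.~K\"ohler-Schindler and V.~Tassion.
Crossing probabilities for planar percolation.
{\em Duke Math. J.}, 172:809--838, 2023.

\bibitem{Nolin} P.~Nolin.
Near-critical percolation in two dimensions.
{\em Electron. J. Probab.}, 13:1562--1623, 2008.

\bibitem{Russo} L.~Russo.
A note on percolation.
{\em Z. Wahrsch. Verw. Gebiete}, 43:39--48, 1978.

\bibitem{SZ} C.~R. Scullard and R.~M. Ziff.
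Critical surfaces for general inhomogeneous bond percolation problems. arXiv:0911.2686, 2009.

\bibitem{SW} P.~D. Seymour and D.~J.~A. Welsh.
Percolation probabilities on the square lattice.
{\em Ann. Discrete Math.}, 3:227--245, 1978.

\bibitem{SE} M.~F. Sykes and J.~W. Essam.
Exact critical percolation probabilities for site and bond problems in two dimensions.
{\em J. Math. Phys.}, 5:1117--1127, 1964.

\bibitem{Tal} M.~Talagrand.
On Russo's approximate zero-one law.
{\em Ann. Probab.}, 22:1576--1587, 1994.

\bibitem{Tassion} V.~Tassion.
Crossing probabilities for Voronoi percolation.
{\em Ann. Probab.}, 44:3385--3398, 2016.

\end{thebibliography}

\end{document}
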